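\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sk}{\mathsf k}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\dbar}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\RG}{RG}

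\title{Anomaly cancellation to all loops in the Courant contact model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Courant contact model is a holomorphic Batalin--Vilkovisky theory, proposed by Kupka, Saberi, Strickland-Constable, and Valach as the twist of ten-dimensional $\mathcal N=1$ supergravity. We add to it the gravitational term of the Green--Schwarz mechanism, and prove that the resulting theory on $\C^5$ can be quantized, with the quantum master equation solved at every loop order, when the gauge algebra is $\mathfrak e_8\oplus\mathfrak e_8$ or $\mathfrak{so}(32)$. The same holds on $\C^9$ for $\mathfrak e_8$, and on $\C^{13}$ without gauge fields.
The proof identifies the model with the classical closed string field theory of a chiral string of central charge $26$. We construct the amplitudes of that string in every genus, and show that loop integration in the target corresponds to the sewing of curves, with the loop momentum fixed by Kirchhoff's laws.
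\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two questions about the Courant contact model lead to this paper. The first, from supergravity, is whether the model exists as a quantum theory. The second, from string theory, is whether it has a worldsheet. We answer the second and use the answer to settle the first.

\subsection{First motivation: quantizing twisted supergravity}
Green and Schwarz showed that the one-loop anomaly of $\mathcal N=1$ supergravity in ten dimensions can be cancelled for the gauge groups $SO(32)$ and $E_8\times E_8$ \cite{GS}. Costello and Li introduced twisted supergravity \cite{CL1} as a sector in which one can hope to carry out the entire perturbative quantization. The twist of the $\mathcal N=1$ theory is a holomorphic field theory in five complex dimensions. Kupka, Saberi, Strickland-Constable, and Valach constructed a Batalin--Vilkovisky (BV) theory from a Courant algebroid, the \emph{Courant contact model}, and conjectured that it describes this twist for any gauge group \cite{KSSV}. Their construction is classical.

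To quantize the model one has to solve the quantum master equation. In a holomorphic theory this is not a one-loop problem, because graphs that can contribute to the anomaly occur at every loop order \cite{GKW,Wang}. The closest earlier results are the following.
\begin{itemize}
\item Costello and Li quantized type I BCOV theory coupled to $SO(32)$ holomorphic Chern--Simons theory on $\C^5$, to all orders and uniquely \cite{CL2}. Their argument is a cancellation between open and closed strings at large $N$. It needs a family of matrix algebras, and does not apply to exceptional gauge groups. (For BCOV theory itself, see also the recent preprint \cite{exact}.)
\item Ashmore, Murgas Ibarra, Strickland-Constable, and Svanes studied a constrained model at one loop, and found that its anomaly factorizes as in $SO(32)$ and $E_8\times E_8$ supergravity \cite{AMSS}. That model is a reduction of the Courant contact model \cite{JKSSV}.
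\item Wang proved that the Feynman integrals of holomorphic theories on $\C^n$ are ultraviolet finite \cite{Wang}. Anomalies are therefore the only obstacle.
\end{itemize}

The Green--Schwarz mechanism needs the term $\tr R^2$ in the Bianchi identity, which two-derivative supergravity lacks. We include it by an explicit correction to the Courant contact model, and call the result the \emph{heterotic contact model}. Our main result (Theorem~\ref{thm:main}) is:
\begin{quote}
\emph{For the gauge algebras $\mathfrak e_8\oplus\mathfrak e_8$ and $\mathfrak{so}(32)$, the heterotic contact model on $\C^5$ admits a quantization to all orders in $\hbar$.}
\end{quote}
Quantization is meant in the sense of Costello \cite{Cos}. The theorem also covers $\C^9$ with gauge algebra $\mathfrak e_8$ and $\C^{13}$ with no gauge fields; one-loop anomaly factorization in these dimensions goes back to \cite{TM,SW}. To our knowledge, no result beyond one loop was available for $\mathfrak e_8\oplus\mathfrak e_8$ or in the two higher dimensions. For $\mathfrak{so}(32)$ we obtain a counterpart of the existence theorem of \cite{CL2} with a nondegenerate BV pairing. The theorem concerns the model itself, and its proof does not use the conjecture of \cite{KSSV}.

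\subsection{Second motivation: a worldsheet for the contact model}
The fields of conformal weight zero and one in a $\beta\gamma$ system form a deformation of a Courant algebroid, and this structure is visible in the BRST complex \cite{Zei}. Costello and Williams took the $\beta\gamma$ system on a fivefold as the chiral part of the heterotic string, and compared its gauge symmetries with those of the type I topological string \cite{CW}. This suggests that the contact model is a closed string field theory in the sense of Zwiebach \cite{Zw}. If so, modular invariance should cancel its anomalies in every genus, as it does in genus one \cite{SW}.

There are two difficulties. In positive genus $\beta$ has zero modes, so the naive correlators diverge. Moreover, the vertices of this string are local functionals on the target, on which the BV Laplacian is not defined.

We resolve both by decorating the worldsheet with two contractible choices. The first is a space $\cA$ of cycles along which the periods of $\beta$ vanish. The second is a quadratic form $U$ in the momenta, which smears the vertex in the antiholomorphic directions. One can think of $U$ as the power dissipated in a network of resistors. When two punctures are joined through a resistor, Kirchhoff's laws determine the current through it, and this linear relation supplies the new cycle in $\cA$. The same relation is the saddle point of the Gaussian loop integral in the target. Sewing then agrees exactly with the regularized BV Laplacian.

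Several ingredients are borrowed. Fixing the periods of $\beta$ is a form of chiral splitting \cite{DP}. The description of holomorphic Feynman integrals as integrals over regions of holomorphic loop momenta comes from \cite{BGKWY,GKW}. The existence argument for string vertices is due to Sen and Zwiebach \cite{SZ} and to Costello \cite{CosGW}.

\subsection{Outline}
In \S\ref{sec:back} we recall the contact model, the definition of a quantization, and the facts about conformal blocks that we use. In \S\ref{sec:het} we define the heterotic contact model and show that it is determined by its three-point amplitude. The target-space analysis is in \S\ref{sec:feyn}, which reduces quantization to solving the master equation at a single scale, with no locality requirement.

The worldsheet theory is constructed in \S\ref{sec:string}, independently of \S\ref{sec:feyn}. In \S\ref{sec:quant} we combine the two sides and prove the main theorem.

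\subsection{Notation and conventions}
We work with complex super vector spaces and leave Koszul signs implicit. The integer $n\ge5$ is odd. Coordinates on $\C^n$ are $y^\mu$, integrals over $\C^n$ include the factor $d^ny$, and $z,w$ are coordinates on curves. A pair $(g,m)$ always satisfies $m\ge1$ and $2g-2+m>0$. Functionals are taken modulo constants, so terms with $m=0$ are discarded. The symbol $\doteq$ means equality up to a nonzero constant that does not depend on $g$ or $m$. A \emph{gauge transformation} of a solution of a master equation refers to the usual action on Maurer--Cartan elements of a pronilpotent dg Lie algebra.

\section{Background}\label{sec:back}

\subsection{The Courant contact model}
Let $\fg$ be a Lie algebra with an invariant inner product. Put $\cO=\Omega^{0,\bullet}(\C^n)$ and $E_\fg=\C^n\oplus(\C^n)^\vee\oplus\fg$. A section $u=x+\alpha+s$ of $\mathcal E=\cO\otimes E_\fg$ consists of a vector field, a one-form, and a $\fg$-valued function. The formulas
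\begin{equation}\label{eq:courant}
\begin{gathered}
\la u,u'\ra=\alpha(x')+\alpha'(x)+\la s,s'\ra,\qquad \rho(u)=x^\mu\partial_\mu,\\
[u,u']=\rho(u)u'-\rho(u')u+\la\partial u,u'\ra+[s,s']
\end{gathered}
\end{equation}
make $\mathcal E$ a Courant algebroid over $\cO$.

Its Courant contact model \cite[\S5]{KSSV} has fields $f\in\cO[2]$, $\xi\in\mathcal E[1]$, and $\lambda=1+\nu$ with $\nu\in\cO$. The symplectic form and the action are
\begin{equation}\label{eq:ccm}
\omega=\delta\int\lambda\left(\delta f+\tfrac12\la\xi,\delta\xi\ra\right),\qquad
S=S_{\dbar}+\int\lambda\left(\rho(\xi)f+\tfrac16\la\xi,[\xi,\xi]\ra\right),
\end{equation}
where $S_{\dbar}$ is the Hamiltonian of $\dbar$. It is proved there that $\{S,S\}=0$, and that the $\xi$-component of the Hamiltonian vector field of $S$ is $\dbar\xi+\partial f+\frac12[\xi,\xi]$.

The underlying free theory has fields $\cO\otimes W$, where
\[W=\C[2]\oplus E_\fg[1]\oplus\C\]
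carries an even symplectic form $\omega_W$. Its differential is $Q=\dbar+Q_0$. Writing $p_\mu=\partial/\partial y^\mu$, the operator $Q_0$ is
\begin{equation}\label{eq:Q0}
\C\xrightarrow{\ 1\mapsto p\ }E_\fg\xrightarrow{\ u\mapsto p\cdot x\ }\C .
\end{equation}

\subsection{Quantization of holomorphic theories}\label{ssec:quant}
Let $\Pol_m$ be the ring of polynomials in $p_1,\dots,p_m\in(\C^n)^\vee$ modulo $\sum p_i=0$. The \emph{holomorphic local functionals} of arity $m$ are the elements of
\[\Loc_m=\left((W^\vee)^{\otimes m}\otimes\Pol_m\right)^{\Sym_m}.\]
Such an element acts on $m$ fields by differentiating, multiplying, and integrating. We grade $\Loc_m$ by giving $\nu,\xi,f$ the degrees $0,1,2$. Integration is odd, so elements of odd degree are even functionals. The operator $\dbar$ acts on $\Loc_m$ by zero, $Q_0$ has degree $1$, and the BV bracket has degree $-2$.

Write $\bar p^\mu=\partial/\partial\bar y^\mu$, and let $\eta^\mu$ be contraction with this vector field, so that $[\dbar,\eta]=\bar p$. On a Fourier mode, $\bar p$ is minus the complex conjugate of $p$. We use the gauge fixing operator $-p\cdot\eta$, whose commutator with $Q$ is the Laplacian $-p\cdot\bar p$. Let $\sk_t$ be the integral kernel of
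\[\exp\left(t\,p\cdot\bar p+dt\,p\cdot\eta\right),\]
regarded as a differential form in $t>0$.

Contraction with $\omega_W^{-1}\otimes\sk_L$, at fixed $L$, defines the BV Laplacian $\Delta_L$ and the bracket $\{\,,\}_L$. The propagator is, up to a conventional sign, $\omega_W^{-1}\otimes\int_\varepsilon^L\sk_t$. We write $\RG_{\varepsilon,L}(I)$ for the sum over connected graphs with this propagator and with vertices $I$, each loop weighted by $\hbar$.

\begin{dfn}[{\cite[Chapter 5]{Cos}}]\label{dfn:quant}
A \emph{quantization} of a classical interaction $I_0$ is a family of even functionals $I[L]=\sum\hbar^gI_{g,m}[L]$, for $L>0$, such that:
\begin{enumerate}
\item $I[L]=\RG_{\varepsilon,L}(I[\varepsilon])$;
\item as $L\to0$, each $I_{g,m}[L]$ has an asymptotic expansion in local functionals, and $I[L]\to I_0$ modulo $\hbar$;
\item the \emph{quantum master equation} holds, that is,
\[O[L]\coloneqq QI[L]+\hbar\Delta_LI[L]+\tfrac12\{I[L],I[L]\}_L=0.\]
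\end{enumerate}
\end{dfn}
If only (1) is assumed, then $O[L]$ is the derivative of $\RG_{\varepsilon,L}$ at $I[\varepsilon]$ in the direction $O[\varepsilon]$ \cite[Chapter 5]{Cos}.

\subsection{Conformal blocks}\label{ssec:blocks}
A \emph{framed curve} is a compact Riemann surface $\Sigma$ with $m$ punctures and coordinates $z_i$ centred at them, defined on neighbourhoods of disjoint closed unit discs. We write $\Sigma^\circ$ for the complement of the punctures. Given two punctures $+$ and $-$ and a number $0<|q|\le1$, the relation $z_+z_-=q$ defines the \emph{sewn} curve $\Sigma_q$. Curves are connected, except that the curve to be sewn may have two components, each carrying one of the punctures $\pm$. In that case the sewing is \emph{separating}; otherwise it is a \emph{self-sewing}.

Attach a module over a conformal vertex superalgebra to each puncture. A \emph{block} is a functional on the tensor product of the modules that satisfies the Ward identities of $\Sigma^\circ$. We use the following standard facts.
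\begin{itemize}
\item[(B1)] \emph{Propagation} \cite[Chapters 9--10]{FBZ}. A block extends uniquely to a block with additional punctures carrying the vacuum module. This defines correlators of fields on $\Sigma^\circ$. They are meromorphic, obey the operator product expansion, and expand at the punctures into the action of modes.
\item[(B2)] \emph{Connection} \cite[Chapter 17]{FBZ}. A variation of a framed curve is represented by vector fields $\theta=(\theta_i)$ on the punctured discs, modulo meromorphic vector fields regular on $\Sigma^\circ$. Let $T$ be the stress tensor. If the central charge is zero, $\nabla=d+T(\theta)$ is a flat connection on blocks, compatible with propagation.
\item[(B3)] \emph{Sewing} \cite{TUY,DGT,Gui}. Attach contragredient modules to $\pm$. Let $C=\sum_jC_j$ be the inverse of their pairing, decomposed by the eigenvalue $j$ of $L_0$. For a block $\chi$ on $\Sigma$, the series $\chi\circ q^{L_0}C$ satisfies the Ward identities of $\Sigma_q$ order by order, and is a block where it converges. This uses only that $C$ exchanges the modes at the two punctures. For a lattice vertex algebra the series converges, locally uniformly in families \cite[\S13]{Gui}.
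\item[(B4)] \emph{Rank one.} For the vertex algebra of a positive definite even unimodular lattice, the blocks form a line, by factorization \cite{DGT}. The blocks of the ghost system $b,c$ of weights $2,-1$ also form a line, supported in total ghost number $3-3g$ \cite{AGMV,Seg}.
\end{itemize}
In (B3) one assumes that each component has a puncture other than $\pm$. By (B1) this can always be arranged by adding a vacuum puncture, and we do so without comment.

\section{The heterotic contact model}\label{sec:het}

\subsection{The gravitational correction}
Following an idea of Bergshoeff and de Roo \cite{BdR}, we treat the frame bundle as an additional gauge bundle whose inner product has the opposite sign. The corresponding deformation of the Courant bracket appears in \cite{HZ}. For a vector field $x$, let $j(x)\in\cO\otimes\mathfrak{gl}_n$ be minus its Jacobian matrix.

\begin{dfn}
Equip $\fg\oplus\mathfrak{gl}_n$ with the inner product $\la\,,\ra\oplus(-\tr)$. The \emph{heterotic contact model} for $\fg$ is the restriction of the Courant contact model \eqref{eq:ccm} for $\fg\oplus\mathfrak{gl}_n$ to the fields of the form $\xi=x+\alpha+s+j(x)$, with $s$ valued in $\fg$.
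\end{dfn}

It has the same fields as the Courant contact model for $\fg$. Its symplectic form and action differ from \eqref{eq:ccm} by terms with two additional derivatives.

\begin{lem}\label{lem:darboux}
The heterotic contact model is a BV theory. In suitable holomorphic coordinates on field space, it is the free theory $(\cO\otimes W,Q,\omega_W)$ with an interaction $I_{\rm het}\in\prod_{m\ge3}\Loc_m$ of degree $3$.
\end{lem}
\begin{proof}
Define the one-form $\sigma=\frac1{2\lambda}\partial_\mu(\lambda\,\partial x^\mu)$. Integration by parts gives
\[-\tfrac12\int\lambda\tr\left(j(x)\,\delta j(x)\right)=\int\lambda\la\sigma,\delta x\ra.\]
Set
\[\tilde f=f+\tfrac12\la x,\sigma\ra,\qquad\tilde\xi=\lambda^{1/2}(x+\alpha+\sigma+s).\]
This change of variables has a local inverse, and it brings $\omega$ to the constant form $\delta\int(\lambda\,\delta\tilde f+\frac12\la\tilde\xi,\delta\tilde\xi\ra)$. In particular $\omega$ is nondegenerate. The change of variables preserves degrees and commutes with $\dbar$, so the action has the stated shape.

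We have $j([x,x'])=x\,j(x')-x'j(x)+[j(x),j(x')]$, and $\partial f$ is a pure one-form. Hence the Hamiltonian vector field of the ambient model is tangent to our subspace. Its restriction is the Hamiltonian vector field of the restricted action and annihilates that action. This is the classical master equation.
\end{proof}

\subsection{Characterizing the model}
The \emph{amplitude} of an interaction of degree $3$ is the value of its cubic term on momenta $p_i\ne0$ and vectors $\epsilon_i=x_i+\alpha_i+s_i\in E_\fg$ with $p_1+p_2+p_3=0$ and $p_i\cdot x_i=0$. With indices modulo three, put $v_i=x_i\cdot p_{i+1}=-x_i\cdot p_{i-1}$.

\begin{lem}\label{lem:amp}
The amplitude of $I_{\rm het}$ is a nonzero multiple of
\begin{equation}\label{eq:amp}
v_1\la\epsilon_2,\epsilon_3\ra+v_2\la\epsilon_3,\epsilon_1\ra+v_3\la\epsilon_1,\epsilon_2\ra+\la[s_1,s_2],s_3\ra+v_1v_2v_3 .
\end{equation}
\end{lem}
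\begin{proof}
When $\nu=0$ and $x$ is divergence-free, $\sigma=0$, so the change of variables above has no effect. We must therefore evaluate $\la[u_1,u_2],u_3\ra$ on $u_i=(\epsilon_i+j_i)e^{p_i\cdot y}$, where $j_i=-x_i\otimes p_i$. By \eqref{eq:courant}, this gives the first four terms of \eqref{eq:amp}, computed in $\fg\oplus\mathfrak{gl}_n$. Since $\tr(j_ij_{i+1})=-v_iv_{i+1}$ and $\tr([j_1,j_2]j_3)=2v_1v_2v_3$, the summand $\mathfrak{gl}_n$ contributes $(3-2)v_1v_2v_3$.
\end{proof}

\begin{prop}[Rigidity]\label{prop:rigid}
Two solutions of $Q_0I+\frac12\{I,I\}=0$ of degree $3$ in $\prod_{m\ge3}\Loc_m$ that have the same amplitude are gauge equivalent.
\end{prop}
\begin{proof}
The complex $K=((W^\vee)^{\otimes m}\otimes\Pol_m,Q_0)$ consists of free $\Pol_m$-modules in nonnegative degrees. Let $Y\subset\operatorname{Spec}\Pol_m$ be the union of the subspaces $p_i=0$. It has codimension $n>3$, so the local cohomology $H^k_Y(\Pol_m)$ vanishes for $k\le3$. Thus $\mathbb H^3_Y(K)=0$, and $H^3(K)$ injects into the third hypercohomology of $K$ on the complement of $Y$.

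For $p\ne0$, the complex \eqref{eq:Q0} has cohomology $p^\perp/p$ in the middle and nowhere else. Away from $Y$, therefore, $K$ is quasi-isomorphic to the vector bundle $\bigotimes_i(p_i^\perp/p_i)^\vee$ placed in degree $m$. It follows that $H^3(K)=0$ for $m>3$, and that for $m=3$ a class is determined by its amplitude. The same holds after taking $\Sym_m$-invariants.

If two solutions agree below arity $m$, their difference in arity $m$ is closed, hence exact. A gauge transformation of arity $m$ removes it, and we continue by induction.
\end{proof}

\section{Feynman integrals and resistor networks}\label{sec:feyn}

\subsection{Gaussian vertices}
Let $\R^m_0\subset\R^m$ be the hyperplane of vectors with sum zero, and $\cU_m$ the cone of positive semidefinite symmetric bilinear forms on it. Let $p_i,\bar p_i,\eta_i$ act on the $i$th factor of $\cO^{\otimes m}$. For $U\in\cU_m$ write $U(p,\eta)=\sum_\mu U(p_\mu,\eta^\mu)$, and similarly for $U(p,\bar p)$.

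\begin{dfn}
The \emph{Gaussian vertex} is the differential form on $\cU_m$, valued in functionals of $m$ compactly supported Dolbeault forms, given by
\[\sG_m=\int_{\C^n}\circ\ \mathrm{mult}\circ\exp\left(U(p,\bar p)+dU(p,\eta)\right).\]
\end{dfn}
This makes sense because $\sum p_i$, $\sum\bar p_i$, and $\sum\eta_i$ vanish under the integral, and $U(p,\bar p)\le0$ on Fourier modes. The form $\sG_m$ is odd. The exponent is $[d+\dbar,U(p,\eta)]$, so $(d+\dbar)\sG_m=0$.

Let $\Gamma$ be a connected graph with $m$ legs and $h$ loops. Assign a form $U_v$ to each vertex and a resistance $t_e>0$ to each edge. For $p\in\R^m_0$, consider the real flows $k=(k_e)$ that are conserved at the vertices and have inflow $p$ at the legs. The quadratic function
\begin{equation}\label{eq:power}
\tilde U(p,k)=\sum_vU_v+\sum_et_ek_e^2,
\end{equation}
in which $U_v$ is evaluated on the flows entering $v$, has a unique minimum $k=\kappa(p)$. The map $\kappa$ is linear, and the minimum value is a form $U\in\cU_m$. Both depend smoothly on $(U_v,t_e)$, and they are homogeneous of degrees $0$ and $1$ respectively. Put
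\[d^n\kappa_e=\prod_{\mu=1}^nd\kappa_e(p_\mu),\]
where $d$ acts on the coefficients of the linear form $\kappa_e$.

\begin{lem}\label{lem:gauss}
Place $\sG$ at the vertices of $\Gamma$ and $\sk_{t_e}$ on its edges, and insert a polynomial $N(p,k)$ in the holomorphic momenta. For any spanning tree $\tau$, the contraction equals
\[\pm c_n^h\,N(p,\kappa(p))\prod_{e\notin\tau}d^n\kappa_e\wedge\sG_m(U),\]
as a differential form in $(U_v,t_e)$. Here $c_n\ne0$ depends only on $n$, and the sign is the Koszul sign.
\end{lem}
\begin{proof}
Take the Fourier transform in $y$ and in $d\bar y$. Each vertex conserves $(p,\bar p,\eta)$. The contraction becomes an integral, over loop variables $(k_e,\bar k_e,\zeta_e)_{e\notin\tau}$ with $\zeta_e$ odd, of
\[N\exp\left(\tilde U\left((p,k),(\bar p,\bar k)\right)+d\tilde U\left((p,k),(\eta,\zeta)\right)\right).\]
Put $k'=k-\kappa(p)$, $\bar k'=\bar k-\kappa(\bar p)$, and $\zeta'=\zeta-\kappa(\eta)$. Since $\kappa$ is real, $\bar k'$ is minus the conjugate of $k'$. Completing the square gives $\tilde U=U(p,p)+M(k',k')$, with $M$ a positive definite $h\times h$ matrix. The exponent is then
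\[U(p,\bar p)+dU(p,\eta)+M(k',\bar k')-M(d\kappa(p),\zeta')+\left[dM(k',\zeta')-M(k',d\kappa(\eta))\right].\]
The bracketed term is nilpotent, linear in $k'$, and independent of $\bar k'$. Apart from the Gaussian $e^{M(k',\bar k')}$, the integrand is thus a holomorphic polynomial in $k'$. Integration over $k'$ sets $k'=0$ and produces $(\det M)^{-n}$, times a constant for each loop. The Berezin integral over $\zeta'$ produces $\pm(\det M)^n\prod d^n\kappa_e$.
\end{proof}

\begin{dfn}
Consider the functionals $\int_Y\chi\wedge u^*\sG_m\circ N$, where $Y$ is a compact oriented manifold with corners, $\chi$ is a smooth form on $Y$, $u\colon Y\to\cU_m$ is smooth, and $N\in(W^\vee)^{\otimes m}\otimes\Pol_m$. Let $\cF_m$ be the space of symmetric elements in their span, and put $\cF=\prod_{g,m}\hbar^g\cF_m$. The \emph{weight} of $\hbar^g\cF_m$ is $3g-2+m\ge1$.
\end{dfn}

By Stokes' theorem $Q$ preserves $\cF$. By Lemma~\ref{lem:gauss} for graphs with one edge, so do $\hbar\Delta_L$ and $\{\,,\}_L$. The operator $Q$ preserves weight, $\hbar\Delta_L$ raises it by one, and the bracket adds weights. Hence $\cF$ is pronilpotent.

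An element of $\cF_m$ has a unique symbol $F(p,\bar p,\eta)$, which is an entire function of independent variables. For $r\ge0$ define $\sR_rF=F(p,r\bar p,r\eta)$. This replaces $u$ by $ru$, so it preserves $\cF_m$, and $\sR_0$ is a projection onto $\Loc_m$. The operators $\sR_r$ commute with $Q$. Lemma~\ref{lem:gauss} and homogeneity give, for $r>0$,
\begin{equation}\label{eq:scale}
\sR_r\Delta_L=\Delta_{rL}\sR_r,\qquad\sR_r\{F,F'\}_L=\{\sR_rF,\sR_rF'\}_{rL}.
\end{equation}
The second identity also holds for $r=0$, with the classical bracket on the right.

\begin{lem}\label{lem:homotopy}
There is an operator $\sH$ on $\cF_m$ with $[Q,\sH]=1-\sR_0$ and $\sH\sR_0=\sR_0\sH=0$.
\end{lem}
\begin{proof}
On symbols, $\dbar$ acts as the Koszul differential $\bar p\cdot\partial_\eta$, up to an overall sign. With the same sign, put
\[\sH F=\int_0^1\sR_r(\eta\cdot\partial_{\bar p}F)\,\frac{dr}r.\]
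This anticommutes with $Q_0$, and the identities follow from Euler's formula. The operator replaces $(Y,u)$ by $([0,1]\times Y,ru)$, so it preserves $\cF_m$.
\end{proof}

\subsection{Finiteness}
The convergence asserted in the next statement is Wang's theorem \cite{Wang}. We give a proof because we need to know that the limit lies in $\cF$.

\begin{prop}\label{prop:finite}
Let $I\in\prod_{g,m}\hbar^g\Loc_m$ be even. Then $I[L]=\lim_{\varepsilon\to0}\RG_{\varepsilon,L}(I)$ exists and lies in $\cF$. It satisfies
\[I[L]=\sR_LI[1],\qquad\sR_0I[1]=I,\]
as well as conditions (1) and (2) of Definition~\ref{dfn:quant}, with $I_0=I\bmod\hbar$.
\end{prop}
\begin{proof}
The contribution of a graph with $l$ edges is the integral over $[\varepsilon,L]^l$ of the form in Lemma~\ref{lem:gauss}, with all $U_v=0$. Let $\kappa^\tau$ be the unique flow supported on a spanning tree $\tau$. Kirchhoff's formula states that
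\[\kappa=\frac{\sum_\tau t^\tau\kappa^\tau}{\sum_\tau t^\tau},\qquad t^\tau=\prod_{e\notin\tau}t_e.\]
Parametrize the sector $t_1\le\dots\le t_l\le L$ by $t_i=Lr_ir_{i+1}\cdots r_l$, with $r\in[0,1]^l$. The exponent of $r_i$ in $t^\tau$ is the number of edges $e\le i$ outside $\tau$. The tree chosen greedily in increasing order of $e$ minimizes all these exponents at once. After division by its monomial, numerator and denominator are polynomials in $r$, and the denominator is at least $1$. So $\kappa$ and $U=\sum t_e\kappa_e^2$ are smooth on the closed cube. Summing over sectors shows that the limit exists and lies in $\cF$.

Homogeneity gives $I[L]=\sR_LI[1]$. After applying $\sR_0$, the integrand is pulled back along $t\mapsto\kappa$, which is constant on rays. Its top-degree part therefore vanishes if $l>0$, and $\sR_0I[1]=I$. Condition (1) follows by subdividing the domains of integration. Condition (2) is the Taylor expansion of $\sR_LI[1]$ at $L=0$, whose coefficients have polynomial symbols.
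\end{proof}

\subsection{Restoring locality}
\begin{prop}\label{prop:local}
Let $J\in\cF$ be an even solution of
\begin{equation}\label{eq:qme1}
QJ+\hbar\Delta_1J+\tfrac12\{J,J\}_1=0.
\end{equation}
Then there is an $I\in\prod_{g,m}\hbar^g\Loc_m$ such that $I[L]$ is a quantization of $\sR_0J\bmod\hbar$.
\end{prop}
\begin{proof}
We construct $I$ together with a gauge transformation taking $J$ to $I[1]$. Suppose that $J$ and $I[1]$ agree below weight $N$; for $N=1$ take $I=0$. Let $F$ be the part of $J-I[1]$ of weight $N$.

Comparison with \eqref{eq:qme1} shows that the defect $O[1]$ of $I[1]$ vanishes below weight $N$, and that its part of weight $N$ is $O_N[1]=-QF$. By \eqref{eq:scale}, $O[L]=\sR_LO[1]$. On the other hand, a graph with at least one edge has greater weight than any of its vertices. The last statement of \S\ref{ssec:quant} therefore shows that $O_N[L]$ is independent of $L$. Letting $L\to0$ gives $QF=\sR_0QF$. Hence $\sH QF=0$, and Lemma~\ref{lem:homotopy} gives
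\[F=\sR_0F+Q\sH F.\]
Replace $I$ by $I+\sR_0F$. Apply to $J$ the gauge transformation with parameter $\sH F$, which subtracts $Q\sH F$ and otherwise changes only higher weights. Now $J$ and $I[1]$ agree through weight $N$.

In the limit $O[1]=0$, and so $O[L]=0$ for all $L$. Modulo $\hbar$, the map $\sR_0$ is a morphism of dg Lie algebras, and it annihilates all the gauge parameters used. Thus $\sR_0J\bmod\hbar$ never changes, and it equals $\sR_0I[1]=I$ modulo $\hbar$.
\end{proof}

\section{The chiral string}\label{sec:string}

\subsection{States}
From now on, fix a positive definite even unimodular lattice of rank $26-2n$. Let $V$ be its vertex algebra and $\fg$ the Lie algebra of fields of weight one in $V$. The lattices $E_8^2$, $D_{16}^+$, $E_8$, and $0$ give
\begin{equation}\label{eq:list}
(n,\fg)=(5,\mathfrak e_8\oplus\mathfrak e_8),\quad(5,\mathfrak{so}(32)),\quad(9,\mathfrak e_8),\quad(13,0),
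\end{equation}
with the inner product for which roots have square length two.

Let $\beta_\mu$ and $\dot\gamma^\mu$ be even currents whose only singular operator product is
\[\beta_\mu(z)\,\dot\gamma^{\mu'}(w)\sim\frac{\delta_\mu^{\mu'}}{(z-w)^2}.\]
The stress tensor ${:}\beta\cdot\dot\gamma{:}$ has central charge $2n$. Let $F_p$ be the Fock module generated by a vector $|p\ra$ on which the zero modes of $\beta$ and $\dot\gamma$ are $p$ and $0$. One should think of $\dot\gamma$ as $\partial_z\gamma$ and of $|p\ra$ as $e^{p\cdot\gamma}$, which has weight zero. Adding the ghosts, put
\[\cH_p=F_p\otimes V\otimes\mathrm{Gh}.\]

The total central charge is zero. So the BRST operator $Q_B$ squares to zero, satisfies $[Q_B,b]=T$, and is the zero mode of a primary current. The module $\cH_p$ is irreducible, with contragredient $\cH_{-p}$. We identify all the $\cH_p$ as vector spaces using the oscillator basis. Then $L_0$ and $C$ are independent of $p$, the eigenvalues of $L_0$ are integers, and $C$ is odd.

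The whole structure is invariant under the scaling
\begin{equation}\label{eq:torus}
(\beta,\dot\gamma,p)\mapsto(r\beta,r^{-1}\dot\gamma,rp).
\end{equation}
We will use repeatedly that an invariant polynomial in the momenta is constant.

To $\epsilon=x+\alpha+s\in E_\fg$ we associate the current $\epsilon(z)=x\cdot\beta(z)+\alpha\cdot\dot\gamma(z)+s(z)$. The double pole in $\epsilon(z)\epsilon'(w)$ has coefficient $\la\epsilon,\epsilon'\ra$.

\begin{lem}\label{lem:states}
The subspace $\ker b_0\cap\ker L_0\subset\cH_p$ can be identified with $W$, independently of $p$, so that $Q_B=Q_0$ and $b_0C_0\doteq\omega_W^{-1}$. The fields $f,\xi,\nu$ correspond to ghost numbers $0,1,2$.
\end{lem}
\begin{proof}
The subspace consists of the first excitations of $c_1|p\ra$, which are
\[|p\ra,\qquad c_1\epsilon_{-1}|p\ra,\qquad c_{-1}c_1|p\ra.\]
For the matter Virasoro modes, $L_{-1}|p\ra=p\cdot\dot\gamma_{-1}|p\ra$ and $L_1\epsilon_{-1}|p\ra=(p\cdot x)|p\ra$. Hence $Q_B$ is \eqref{eq:Q0}, after rescaling the first and last vectors.

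The tensor $b_0C_0$ is annihilated by $b_0$ in both factors, so it lies in $W\otimes W$. It has ghost number two, and its component in $E_\fg\otimes E_\fg$ is a nonzero multiple of the inverse inner product. It is closed, since $C$ is closed and $[Q_B,b_0]=L_0$. Closedness for all $p$ determines the two remaining components, as it does for $\omega_W^{-1}$.
\end{proof}

\subsection{Periods and markings}
Attach $\cH_{p_1},\dots,\cH_{p_m}$, with $\sum p_i=0$, to a framed curve of genus $g$. For $a\in H_1(\Sigma^\circ,\C)$ consider the insertions
\[\beta_\mu(a)=\frac1{2\pi i}\oint_a\beta_\mu,\qquad\gamma^\mu(a)=\oint_a\dot\gamma^\mu.\]
Inserting one of these currents changes a Ward identity by an exact one-form, so the periods are operators on the space of blocks. By (B1) and (B2) they satisfy
\[[\gamma^\mu(a'),\beta_{\mu'}(a)]=\delta^\mu_{\mu'}\,(a\cdot a'),\qquad[\nabla,\beta(a)]=\beta(da),\qquad[\nabla,\gamma(a)]=\gamma(da),\]
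and their other commutators vanish. Here $a\cdot a'$ is the intersection pairing, with the appropriate sign, and $d$ is the Gauss--Manin connection. For the loop $o_i$ around the $i$th puncture, $\beta(o_i)=p_i$ and $\gamma(o_i)=0$.

Let $\mathcal N\subset H_1(\Sigma,\C)$ be the annihilator of the holomorphic differentials. By Riemann's bilinear relations it is Lagrangian, and it is negative definite for one of the two Hermitian forms $\pm i\,a\cdot\bar a$. We fix that form.

\begin{dfn}
A \emph{marking} is a $g$-dimensional subspace $\cA\subset H_1(\Sigma^\circ,\C)$ that injects into $H_1(\Sigma,\C)$ and on which the Hermitian form is nonnegative.
\end{dfn}

The span of a system of $A$-cycles is an example. Split $H_1(\Sigma^\circ,\C)$ orthogonally into positive, negative, and null parts. Markings are then the graphs of the linear maps $H_+\to H_-\oplus H_0$ whose first component has norm at most one, so they form a convex set. Let $\cA^\perp$ be the orthogonal of $\cA$ for the intersection pairing. The image of $\cA$ in $H_1(\Sigma,\C)$ is complementary to $\mathcal N$. Since $\mathcal N$ is Lagrangian, so is the image of $\cA^\perp$.

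\begin{lem}\label{lem:line}
The blocks annihilated by $\beta(\cA)$ and $\gamma(\cA^\perp)$ form a line $\cL$. The Fock factor of such a block, normalized to be $1$ on $\bigotimes|p_i\ra$, is polynomial in the momenta and invariant under \eqref{eq:torus}. Its one-point function of $\dot\gamma$ on $\bigotimes|p_i\ra$ vanishes.
\end{lem}
\begin{proof}
By (B4) we need only consider the Fock factor. A meromorphic one-form with vanishing periods on $\cA$, or on $\cA^\perp$, is determined by its polar parts. Apply this to the one-point functions of $\beta$ and $\dot\gamma$ on an arbitrary state. It expresses the action of a creation mode through annihilation and zero modes. By induction, the block is determined by its value on $\bigotimes|p_i\ra$.

For existence, let $P_\mu$ be the one-form with simple poles of residues $p_{i\mu}$ and vanishing $\cA$-periods. Let $\varpi(z,w)$ be the bidifferential whose only singularity is $dz\,dw/(z-w)^2$ and whose $\cA$-periods in $z$ vanish. Define correlators by Wick's rule, with $\la\beta_\mu\ra=P_\mu$, $\la\dot\gamma\ra=0$, and propagator $\varpi$ between $\beta_\mu(z)$ and $\dot\gamma^\mu(w)$. Their expansions at the punctures give a block annihilated by $\beta(\cA)$. The period of $\varpi$ in $w$ along $a'$ is a holomorphic differential in $z$, whose period along $a\in\cA$ is $\pm2\pi i\,(a\cdot a')$. It therefore vanishes for $a'\in\cA^\perp$. The remaining claims are visible from Wick's rule.
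\end{proof}

The normalization in Lemma~\ref{lem:line} identifies the lines $\cL$ for different momenta. We thus have a single line bundle on the space of marked curves, whose sections are blocks depending polynomially on $p$. Put
\[\hat\cL=(\det\cA)^{\otimes n}\otimes\cL,\]
where $\det\cA$ has the parity of $g$. By (B4), $\hat\cL$ is odd for every $g$.

Choose locally a basis $A_1,\dots,A_g$ of $\cA$, and cycles $B^\ell$ with $A_k\cdot B^\ell=\delta_k^\ell$. With repeated indices summed, define the operator-valued one-form
\[X=\beta_\mu(dA_\ell)\,\gamma^\mu(B^\ell).\]
Its restriction to $\cL$ does not depend on the choice of the $B^\ell$.

\begin{lem}\label{lem:flat}
The operator $\nabla-X$ is a flat connection on $\cL$, independent of the momenta. Via the basis $A_\ell$ it defines a flat connection on $\hat\cL$, which does not depend on that basis.
\end{lem}
\begin{proof}
Let $Z$ be a nonvanishing section of $\cL$, and $a$ a section of $\cA^\perp$. For any cycle $a'$ we have $\gamma(a')Z=(A_\ell\cdot a')\gamma(B^\ell)Z$. Differentiating the equations $\beta(A_\ell)Z=0$, $\gamma(a)Z=0$, and $A_\ell\cdot a=0$ gives
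\begin{align*}
\beta(A_\ell)\nabla Z&=-\beta(dA_\ell)Z=\beta(A_\ell)XZ,\\
\gamma(a)\nabla Z&=(dA_\ell\cdot a)\gamma(B^\ell)Z=\gamma(a)XZ.
\end{align*}
Hence $\nabla Z=XZ+\phi Z$ for a scalar one-form $\phi$. It is polynomial in the momenta and invariant under \eqref{eq:torus}, so it is independent of them.

From $\nabla^2=0$ we get $d\phi\,Z=(X^2-dX)Z$. The commutation relations show that both $X^2Z$ and $(dX)Z$ equal
\[\beta_\mu(dA_\ell)\,(dA_k\cdot B^\ell)\,\gamma^\mu(B^k)Z.\]
So $d\phi=0$. Finally, for an infinitesimal change of basis $dA_\ell=M_\ell^kA_k$ we have $XZ=-n\tr(M)Z$. Flat sections therefore transform by the power $-n$ of the determinant, which proves the last claim.
\end{proof}

\subsection{Sewing}
We sew markings as follows. In a separating sewing, the new marking is the sum of the images of the two old ones, and the momenta $p_\pm$ are fixed by conservation. A self-sewing depends on an additional parameter, a real linear form $\kappa$ on $\R^m_0$, where $m$ counts the remaining punctures. We set $p_\pm=\pm\kappa(p)$, and adjoin to the image of $\cA$ the cycle
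\begin{equation}\label{eq:newcycle}
A_0=o_+-\kappa(o_1,\dots,o_m).
\end{equation}
This gives a marking. Indeed, $A_0$ is orthogonal to itself and to all cycles coming from $\Sigma^\circ$, while in $H_1(\Sigma_q)$ we have $o_+\ne0$ and $o_+^\perp/o_+=H_1(\Sigma)$.

Put $\hat C=C$ for a separating sewing and $\hat C=A_0^{\otimes n}\otimes C$ for a self-sewing. In the second case $\hat C$ is even.

\begin{thm}\label{thm:sewing}
There are nonzero flat sections $Z_{g,m}$ of $\hat\cL$, equivariant under $\Sym_m$, such that for both kinds of sewing and all $0<|q|\le1$,
\begin{equation}\label{eq:sew}
Z(\Sigma_q)=Z(\Sigma)\circ q^{L_0}\hat C.
\end{equation}
Here $Z$ of a disjoint union is the tensor product. The $Z_{0,m}$ are the usual correlators on the sphere.
\end{thm}
\begin{proof}
Let $Z$ be a nonzero local flat section on the space of curves to be sewn, and put $Z'=Z\circ q^{L_0}\hat C$. We first show that, for small $q$, the series $Z'$ is a nonzero flat section of the pullback of $\hat\cL$ to the space of parameters $(\Sigma,\cA,q,\kappa)$.
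\begin{itemize}
\item \emph{Convergence.} For $V$ this is (B3). The Fock and ghost blocks obey Wick's rule, the latter relative to a basis state on which the block is nonzero. Their one-point functions and propagators are meromorphic, so their Taylor coefficients at $\pm$ grow at most geometrically. The sewing series is therefore a Gaussian sum. It equals a power of a Fredholm determinant $\det(1-K_q)$, times a polynomial in $q^{\pm1}$ and in matrix elements of $(1-K_q)^{-1}$. Here $K_q$ is the matrix of Taylor coefficients of the propagator, weighted by powers of $q$, and its trace norm tends to zero with $q$. So $Z'$ converges, locally uniformly in the parameters, and is a block by (B3). The same holds with additional punctures. By uniqueness in (B1), sewing commutes with the insertion of fields away from the neck.

\item \emph{Period conditions.} It follows that $Z'$ is annihilated by $\beta(\cA)$ and $\gamma(\cA^\perp)$. In a self-sewing, $\beta(A_0)$ acts by $p_+-\kappa(p)=0$. In both cases the orthogonal of the new marking is the image of $\cA^\perp$, because a cycle orthogonal to the neck comes from $\Sigma^\circ$. So $Z'$ lies in the line of Lemma~\ref{lem:line}. Its Fock factor, evaluated on $\bigotimes|p_i\ra$, is at each order in $q$ an invariant polynomial in $(p,p_\pm)$. That value is thus independent of $p$ and of $\kappa$.

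\item \emph{Flatness.} Let $\theta$ represent a variation of $\Sigma$. Read as a \v Cech cocycle on the circles $|z_i|=1$, including those at $\pm$, it represents the induced variation of $\Sigma_q$. A variation of $q$ is a rescaling of $z_+$. Since sewing commutes with the insertion of $T$, it commutes with $\nabla$. At fixed $\kappa$ it also commutes with $X$, because $dA_0=0$ and the old $B^\ell$ can still be used. In the direction of $\kappa$, the covariant derivative is $dZ'+d\kappa(p_\mu)\gamma^\mu(B^0)Z'$. It lies in $\cL$ by Lemma~\ref{lem:flat}, and both of its terms vanish on $\bigotimes|p_i\ra$. So it is zero.

\item \emph{Nonvanishing.} Consider the vectors in $\cH_{p_+}\otimes\cH_{p_-}$ whose insertion into $Z$ gives zero for all states at the other punctures. By the Ward identities and Riemann--Roch, any mode at $\pm$ can be traded for modes at the other punctures, so these vectors form a submodule. It is zero by irreducibility. Hence every nonzero $C_j$ contributes a nonzero coefficient to $Z'$.
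\end{itemize}

Next we show that $\hat\cL$ has trivial monodromy. Markings form a convex set, so the fundamental group of the space of marked curves is the mapping class group of a surface with $m$ boundary circles. This group is generated by Dehn twists. A twist along a boundary circle is a rotation of a coordinate, with monodromy $e^{2\pi iL_0}=1$. Any other twist is a loop $q\mapsto e^{i\varphi}q$ in a sewing family. Along such a loop, $Z'$ is a nonzero flat section, and it is single-valued because $L_0$ has integer eigenvalues. So the global flat sections form a line for each $(g,m)$.

It remains to normalize them. In genus zero, the usual correlators are flat and symmetric, and they satisfy \eqref{eq:sew} by associativity of the operator product. For $g>0$, define $Z_{g,m}$ to be the flat section whose pullback is the self-sewing of $Z_{g-1,m+2}$. It exists and is unique, because the space of sewing parameters is connected. Uniqueness gives equivariance, and \eqref{eq:sew} holds for self-sewings by definition.

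For a separating sewing, the two sides of \eqref{eq:sew} are flat, so they differ by a constant. We show that it is $1$ by induction on the total genus. If one component has positive genus, restrict to the locus where that component is a self-sewing with parameter $q'$, and compare the Laurent coefficients in $(q,q')$. The self-sewing inserts an even element, so the two insertions commute. The claim thus reduces to the separating sewing of lower genus.

This proves \eqref{eq:sew} for small $q$. The left side is holomorphic on a neighbourhood of $0<|q|\le1$, so its Laurent series converges there.
\end{proof}

\subsection{Differential forms on moduli space}
Write $Z_{g,m}=(A_1\wedge\dots\wedge A_g)^{\otimes n}\otimes Z_A$, and define
\begin{equation}\label{eq:Omega}
\Theta_{g,m}=\prod_{\ell=1}^g\prod_{\mu=1}^n\beta_\mu(dA_\ell)\;Z_A,\qquad\Omega_{g,m}=e^{b(\theta)}\,\Theta_{g,m}.
\end{equation}
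Here operators act on functionals by transposition, and $e^{b(\theta)}$ is the usual antighost insertion \cite{AGMV,Zw}. The form $\Theta_{g,m}$ is independent of the basis, since $\beta(\cA)Z_A=0$. It takes values in blocks, so $\Omega_{g,m}$ is independent of the representative $\theta$. Thus $\Omega_{g,m}$ is an odd differential form on the space of marked curves. On fixed states it is polynomial in the momenta.

\begin{prop}\label{prop:forms}
We have $(d+Q_B)\Omega_{g,m}=0$. The pullback of $\Omega$ under a separating sewing is
\[\Omega(\Sigma)\circ\left(1\pm\frac{dq}qb_0\right)q^{L_0}C.\]
Under a self-sewing it is the same expression at $p_\pm=\pm\kappa(p)$, multiplied by $\pm d^n\kappa$. The signs do not depend on $(g,m)$.
\end{prop}
\begin{proof}
Each $\beta_\mu(dA_\ell)$ is a one-form valued in commuting operators, so it squares to zero. Every term of $\nabla Z_A=XZ_A$ begins with one of these one-forms, all of which occur in the product \eqref{eq:Omega}. Hence $\nabla\Theta=0$. Also $Q_B\Theta=0$, by the residue theorem for the BRST current. The relations $[Q_B,b]=T$ and $[T(\theta),b(\theta')]=b([\theta,\theta'])$, with the Maurer--Cartan equation for $\theta$, give the standard identity
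\[(d+Q_B)\,e^{b(\theta)}=e^{b(\theta)}(\nabla+Q_B),\]
which also fixes our sign convention for $b(\theta)$. This proves closedness.

As in the proof of Theorem~\ref{thm:sewing}, sewing commutes with the insertions $b(\theta)$ and with $\beta(dA_\ell)$ for the old cycles. The variation of $q$ contributes $\pm b_0\,dq/q$. By \eqref{eq:newcycle}, the new cycle in a self-sewing contributes $\prod_\mu\beta_\mu(dA_0)=-d^n\kappa$. Now apply \eqref{eq:sew}.
\end{proof}

The substitution $p_+=\kappa(p)$ and the factor $d^n\kappa$ are the ones produced by the loop integral in Lemma~\ref{lem:gauss}.

\section{Quantization of the heterotic contact model}\label{sec:quant}

\subsection{String vertices}
Let $\cP_{g,m}$ be the space of framed curves of genus $g$ with $m$ punctures, equipped with a marking $\cA$ and a form $U\in\cU_m$. We \emph{glue} two punctures as follows. Sew the curve with $q=1$. Join the corresponding legs by an edge of resistance $1$, and obtain $\kappa$ and the new $U$ by minimizing \eqref{eq:power}. In a self-sewing, use this $\kappa$ to sew the marking.

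Gluings along disjoint pairs of punctures commute. Indeed, a quadratic function can be minimized in stages. So after gluing along a graph in any order, $U$ is the minimum of \eqref{eq:power}, and the marking is spanned by the old markings and the cycles $o_e-\kappa_e(o_1,\dots,o_m)$.

We now apply the construction of \cite{SZ,CosGW} to these spaces. Let $C_\bullet$ denote normalized smooth singular chains with complex coefficients. Rotation of $z_i$ gives an operator $D_i$ of degree one; these operators anticommute and square to zero. With variables $u_i$ of degree two, put
\[\mathcal C_{g,m}=\left(C_\bullet(\cP_{g,m})[u_1,\dots,u_m]\right)_{\Sym_m},\qquad\hat\partial=\partial+\sum_iD_i\frac{\partial}{\partial u_i}.\]
This complex computes the homotopy coinvariants of the rotations and permutations. The decorations $(\cA,U)$ form a convex set, so its homology is $H_\bullet(\mathcal M_{g,m})_{\Sym_m}$.

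\emph{Twist-gluing} at $\pm$ sets $u_+=u_-=0$, applies $D_+$, and glues. Since $D_+$ and $D_-$ agree after gluing, it is an odd chain map, symmetric in the two punctures. Summing over pairs of punctures on one curve, or on two curves, defines an operator $\Delta$ and a bracket. Because gluings commute, $\hat\partial+\hbar\Delta$ and the bracket make $\prod\hbar^g\mathcal C_{g,m}$ a dg Lie algebra with odd bracket.

\begin{lem}[Sen--Zwiebach, Costello]\label{lem:vertices}
There is a solution $\cV=\sum\hbar^g\cV_{g,m}$ of
\[\hat\partial\cV+\hbar\Delta\cV+\tfrac12\{\cV,\cV\}=0\]
in which $\cV_{g,m}$ has degree $6g-6+2m$ and $\cV_{0,3}$ is a point.
\end{lem}
\begin{proof}
Proceed by induction on $3g-2+m$. The obstruction to finding $\cV_{g,m}$ is a class in $H_{6g-7+2m}(\mathcal M_{g,m})_{\Sym_m}$. By Harer's theorem \cite{Har}, the rational homology of $\mathcal M_{g,m}$ vanishes above degree $4g-4+m$ if $g>0$, and above degree $m-3$ if $g=0$. This leaves $H_1(\mathcal M_{1,1})$ and $H_1(\mathcal M_{0,4})_{\Sym_4}$, both of which are zero.
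\end{proof}

Restrict $\Omega_{g,m}$ to $W^{\otimes m}$ using Lemma~\ref{lem:states}, and let the $p_i$ act as holomorphic derivatives. For a chain $\sigma$ on $\cP_{g,m}$, let $\Phi(\sigma)$ be the polynomial function of a field $\varphi\in\cO\otimes W$ given by
\[\Phi(\sigma)(\varphi)=\int_\sigma\sG_m\circ\Omega_{g,m}(\varphi,\dots,\varphi).\]
It belongs to $\cF_m$. Extend $\Phi$ by zero to all terms containing some $u_i$.

\begin{prop}\label{prop:map}
The map $\Phi\colon\mathcal C_{g,m}\to\cF_m$ preserves parity and satisfies
\[\Phi\hat\partial\doteq Q\Phi,\qquad\Phi\Delta\doteq\Delta_1\Phi,\qquad\Phi\{\sigma,\sigma'\}\doteq\{\Phi\sigma,\Phi\sigma'\}_1.\]
\end{prop}
\begin{proof}
The integrand is even and $\Sym_m$-equivariant. Its contraction with the rotation of $z_i$ inserts $b_0$, which vanishes on $W$. Hence $\Phi D_i=0$. The integrand is closed for $d+\dbar+Q_0$, so the first identity follows from Stokes' theorem.

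For the other two, pull the integrand back along a twist-gluing and integrate over the circle $|q|=1$. The data $\kappa$ and $U$ do not depend on $q$. By Lemma~\ref{lem:states},
\[\oint\frac{dq}q\,b_0\,q^{L_0}C=2\pi i\,b_0C_0\doteq\omega_W^{-1}.\]
For a self-gluing, Proposition~\ref{prop:forms} therefore gives, up to a nonzero constant,
\[d^n\kappa\wedge\sG_m(U)\circ\Omega_{g,m+2}(\dots,\omega_W^{-1})\Big|_{p_\pm=\pm\kappa(p)}.\]
By Lemma~\ref{lem:gauss} for the graph with one vertex and one edge, this is a constant multiple of the contraction of $\sG_{m+2}\circ\Omega_{g,m+2}$ with $\omega_W^{-1}\otimes\sk_1$. For a separating gluing, use the graph with two vertices and one edge. The forms $\sG_m$ and $\Omega_{g,m}$ are odd for all $(g,m)$, so the Koszul signs in these comparisons do not depend on $(g,m)$. Summing over pairs of punctures gives $\Delta_1$ and $\{\,,\}_1$.
\end{proof}

\subsection{The quantum master equation}

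\begin{thm}\label{thm:main}
Let $(n,\fg)$ be one of
\[(5,\mathfrak e_8\oplus\mathfrak e_8),\qquad(5,\mathfrak{so}(32)),\qquad(9,\mathfrak e_8),\qquad(13,0),\]
with roots of square length two. Then the heterotic contact model for $\fg$ on $\C^n$ admits a quantization. More precisely, there is a series of translation-invariant holomorphic local functionals
\[I=I_{\rm het}+\hbar I_1+\hbar^2I_2+\cdots\]
such that $I[L]=\lim_{\varepsilon\to0}\RG_{\varepsilon,L}(I)$ exists and satisfies the quantum master equation at every scale $L$ and to all orders in $\hbar$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:vertices} and Proposition~\ref{prop:map}, the even element $J'=\Phi(\cV)$ satisfies
\[QJ'+c_1\hbar\Delta_1J'+\tfrac12c_2\{J',J'\}_1=0\]
for some nonzero constants $c_1,c_2$. Hence, for any $r\ne0$, the components
\[J_{g,m}=r^{2g-2+m}\,c_2\,c_1^{-g}\,J'_{g,m}\]
define a solution $J$ of \eqref{eq:qme1}. By \eqref{eq:scale}, $\sR_0J\bmod\hbar$ solves the classical master equation. We identify this solution.

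The functional $\sR_0J_{0,m}$ is a multiple of $\int_{\cV_{0,m}}\Omega_{0,m}$. It contains $2m-6$ antighosts, so by (B4) it is supported on states of total ghost number $2m-3$. A field of degree $k$ corresponds to ghost number $2-k$. Hence $\sR_0J_{0,m}$ has degree $3$.

If $p_i\cdot x_i=0$, the states $c_1(\epsilon_i)_{-1}|p_i\ra$ are primary of weight zero. So the amplitude is their correlator on the sphere, and does not depend on the coordinates. Place them at $z_1,z_2,z_3$ and write $z_{ik}=z_i-z_k$. The ghosts contribute $z_{12}z_{13}z_{23}$. The contractions of the three currents with the exponentials are
\[\frac{v_1z_{23}}{z_{12}z_{13}},\qquad\frac{v_2z_{13}}{z_{12}z_{23}},\qquad\frac{v_3z_{12}}{z_{13}z_{23}}.\]
Two currents contract to $\la\epsilon_i,\epsilon_k\ra/z_{ik}^2$, and the three-point function in $V$ is $\la[s_1,s_2],s_3\ra/(z_{12}z_{13}z_{23})$. The sum of all terms is exactly \eqref{eq:amp}.

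By Lemma~\ref{lem:amp}, we can choose $r$ so that $\sR_0J\bmod\hbar$ and $I_{\rm het}$ have the same amplitude. By Proposition~\ref{prop:rigid}, they then differ by a gauge transformation with parameter in $\prod\Loc_m\subset\cF$. Apply the gauge transformation of $\cF$ with that parameter to $J$. Since $\sR_0$ is a morphism of dg Lie algebras modulo $\hbar$, we obtain a solution of \eqref{eq:qme1} with $\sR_0J\equiv I_{\rm het}\bmod\hbar$. Proposition~\ref{prop:local} completes the proof.
\end{proof}

\begin{rmk}
The list \eqref{eq:list} enters through two worldsheet conditions. The rank $26-2n$ makes the total central charge vanish, and unimodularity makes the space of blocks of $V$ a line. The proof never computes the local cohomology in which the anomalies of the field theory live. The only obstruction groups that occur at loop level are the homology groups in Lemma~\ref{lem:vertices}.
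\end{rmk}

\begin{rmk}
Theorem~\ref{thm:main} is an existence statement around flat space. The complex structure, the two-form, the gauge field, and the volume form all fluctuate, to all orders. We have not shown that the quantization is unique, nor that \eqref{eq:list} contains every case in which one exists. We also do not treat the curved backgrounds of \cite{KSSV,JKSSV}. The periods of $\beta$ use the affine structure of $\C^n$, so those backgrounds would require a further gluing argument.
\end{rmk}

\end{document}
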